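# Sparse sign matrices without spectral outliers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the nonzero entries of a sparse matrix can always be signed so that the whole spectrum, including its interior gaps, follows the prediction of free probability. If $(b_{ij})$ is symmetric with zero diagonal, entries bounded by one, and at most $d$ nonzero entries per row, then some signing $X$ satisfies
$$\operatorname{sp}(X)\subseteq \operatorname{sp}(T)+Cd^{1/2-c}[-1,1],$$
where $T$ is the weighted adjacency operator of the universal cover. The dimension does not enter, whereas for random signs a logarithmic term is unavoidable. The result extends to matrix coefficients and deterministic perturbations. In particular, arbitrary $d$-regular graphs have signings that converge strongly to free semicircular variables as soon as $d\to\infty$, however slowly. As applications, we obtain towers of 2-lifts that respect the gaps of the universal cover, signed biregular matrices with both Bai–Yin edges, and signed digraphs with spectral radius at most $(1+o(1))\sqrt d$. The proof minimizes a potential built from a pair of indefinite barriers.

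## 1. Introduction

Large Wigner matrices have no eigenvalues away from the support of their limiting spectral distribution. Haagerup and Thorbjørnsen [HT] showed that the same is true for every self-adjoint polynomial in independent GUE matrices, where the limiting spectrum may have many gaps. This property, known as strong convergence, contains much more than a bound on the norm of each matrix. It is natural to ask how much of it survives when the matrices are sparse and their pattern is arbitrary.

To be concrete, let $(b_{ij})$ be a real symmetric $n\times n$ matrix with zero diagonal, $|b_{ij}|\le1$, and at most $d$ nonzero entries in each row. A *signing* is a matrix $X=(\varepsilon_{ij}b_{ij})$ with $\varepsilon_{ij}=\varepsilon_{ji}=\pm1$. For independent random signs, Bandeira and van Handel [BvH] proved that
$$\mathbf E\|X\|\le(1+\epsilon)\,2\sqrt d+C_\epsilon\sqrt{\log n}.$$
The theory of intrinsic freeness [BBvH, BrvH] later located the entire spectrum, provided $d$ exceeds a power of $\log n$. A deterministic version, also with logarithmic errors, appears in [WLZ]. For random signs the dependence on $n$ is genuine: among sufficiently many disjoint cliques, one receives only plus signs and contributes the eigenvalue $d$. The paper [BvH] ends by pointing to this very sparse regime and its connection with 2-lifts of graphs. In that application one is free to choose the signs, so the question becomes whether the logarithm obstructs existence as well.

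For the extreme eigenvalues, it does not. Bilu and Linial [BL] found signings with $\|X\|=O(\sqrt{d\log^3d})$, and conjectured the bound $2\sqrt{d-1}$ for $d$-regular graphs. Marcus, Spielman and Srivastava [MSS1] proved this bound for the largest eigenvalue. The two-sided conjecture is false [X, Be1], but it holds up to a factor $\sqrt2$ [RS], recently improved to $\sqrt5/2$ [Be2]. Dimension-free bounds on the norm of more general signed sums are given in [MSS2, AS, EJ, K1, K2].

These results do not locate the gaps of the spectrum. Interlacing families control one extreme root, and the other methods rely on convexity of the largest eigenvalue. Avoiding a gap is not a convex condition, and making the matrix smaller does not help. Gaps have been controlled for random lifts of large order [BC], and for random signings of graphs with very few short cycles [OW], building on [MOP]. Neither result applies to an arbitrary pattern.

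In this paper we control all gaps at once, for every pattern. Let $T$ be the adjacency operator of the universal cover of the graph $\{ij:b_{ij}\neq0\}$, taken component by component, with the lifted weights $b_{ij}$. For real $z\notin\operatorname{sp}(T)$, let $G_i(z)$ be the diagonal entry of $(z-T)^{-1}$ at any lift of $i$.

**Theorem 1.1.** *There are universal constants $C,c>0$ such that every matrix $(b_{ij})$ as above has a signing $X$ with*
$$\operatorname{sp}(X)\subseteq\operatorname{sp}(T)+Cd^{1/2-c}[-1,1].$$
*Moreover, for every real $z$ outside the set on the right, the number of eigenvalues of $X$ above $z$ equals the number of indices $i$ with $G_i(z)<0$.*

Two aspects of this statement deserve comment.

- The natural scale of the spectrum is $\sqrt d$, and the error is of lower order uniformly in $n$. No assumption is made on girth, expansion or regularity.
- The theorem prescribes the exact number of eigenvalues between any two macroscopic gaps. It therefore gives lower bounds, for instance on smallest singular values.

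The proof works equally well with matrix coefficients. By linearization, this removes the logarithmic sparsity threshold from strong convergence.

**Theorem 1.2.** *Fix $\ell$, and let $d_N\to\infty$. For each $N$, take any $\ell$ simple $d_N$-regular graphs on a common finite vertex set. There are signings of their adjacency matrices which, after division by $\sqrt{d_N}$, give matrices $X_1^N,\dots,X_\ell^N$ with*
$$\|p(X^N)\|\to\|p(\mathsf s)\|,\qquad \operatorname{tr}p(X^N)\to\tau(p(\mathsf s))$$
*for every noncommutative polynomial $p$. Here $\mathsf s_1,\dots,\mathsf s_\ell$ are free standard semicircular variables and $\operatorname{tr}$ is the normalized trace.*

Theorem 1.1 is proved in Section 2. Section 3 treats matrix coefficients and polynomials, and shows that small summands alone do not suffice for a result of this kind. Section 4 gives applications to lifts, rectangular matrices and directed graphs.

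Our starting point is the recent method of Ezeunala and Jiang [EJ] and Kathuria [K1, K2]. They relax the signs to $x\in[-1,1]^E$, model the undecided part by free noise, and use Lehner's formula [L] for the spectral edge as a potential. From these works we take the trace penalty, the use of its Lagrange multiplier, reserves that are concave in $x$, and the averaging of a Hessian over a subspace.

To protect a gap, we replace Lehner's positive definite matrix by two indefinite matrices of the same inertia that enclose $z-X$. This creates a new difficulty. In the definite case, directions in which the potential is unstable can be discarded at little cost. In the indefinite case they may carry the negative curvature that we need. We therefore move only along a matching or a star forest, where the negative part of the Hessian is essentially diagonal. Such a set has only about as many edges as there are vertices, so we must show that the unstable directions are far fewer than the vertices. This is where the sparsity pattern is used.

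Our results concern existence only, and our exponent $c$ is small. We do not determine the optimal error, or treat variance profiles with arbitrarily many very small entries in a row.

**Notation.** We write $\preceq$ for the semidefinite order and $\|\cdot\|_2$ for the Hilbert–Schmidt norm. Scalars are identified with multiples of the identity. The *inertia* of an invertible Hermitian matrix is its number of positive eigenvalues. For a block matrix indexed by vertices, $Y_{ij}$ is the $(i,j)$ block, $P_i$ is the projection onto the block of $i$, and $E_{ij}$ is a matrix unit.

## 2. Proof of Theorem 1.1

Let $(V,E)$ be a finite multigraph without loops. Assume that each vertex meets at most $d$ edges, and that at most $k$ edges join any two vertices. Orient the edges arbitrarily. A *model* consists of a Hermitian matrix $A\in M_V(M_k(\mathbb C))$ and coefficients $a_e\in M_k(\mathbb C)$ with $\|a_e\|\le1$. For $e=(i,j)$, set
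$$Z_e=\frac{E_{ij}\otimes a_e+E_{ji}\otimes a_e^*}{\sqrt d},\qquad
\eta_e(Y)=\frac{E_{ii}\otimes a_eY_{jj}a_e^*+E_{jj}\otimes a_e^*Y_{ii}a_e}{d}.$$
Put $X(x)=A+\sum_ex_eZ_e$ and $\eta=\sum_e\eta_e$.

A *$\gamma$-certificate* for the model is a continuous, nonincreasing path $\Gamma(y)$, $|y|\le\gamma/2$, of invertible Hermitian matrices such that
$$\|\Gamma(y)\|\le2/\gamma,\qquad\|\Gamma(y)^{-1}+\eta(\Gamma(y))+A-y\|\le\gamma/8.$$
Thus $\Gamma$ approximately solves the matrix Dyson equation on a gap around zero. All our results follow from the next statement.

**Proposition 2.1.** *There is a universal constant $C_0\geq 3$ with the following property. Suppose that $0<\gamma\le1$, that $q$ models on $(V,E)$ have $\gamma$-certificates, and that $d\ge(2kq/\gamma)^{C_0}$. Then there is $\varepsilon\in\{-1,1\}^E$ such that, in each of the models, $y-X(\varepsilon)$ is invertible and has the inertia of $\Gamma(0)$ for all $|y|\le\gamma/8$.*

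We first deduce the theorem. For this purpose divide $X$ and $T$ by $\sqrt d$, so that $\|T\|\le2$.

**Lemma 2.2.** *Suppose that $\operatorname{dist}(z,\operatorname{sp}T)\ge\gamma$, $\gamma\le 1$ and $\sqrt d\ge64\gamma^{-3}$. Then $\Gamma(y)=\operatorname{diag}(G_i(z+y))$ is a $\gamma$-certificate for the model with $k=1$, $a_{ij}=b_{ij}$ and $A=-z$.*

*Proof.* Continuity, monotonicity and the bound $2/\gamma$ follow from the spectral theorem. Let $\mathcal R=(z+y-T)^{-1}$, and let $v,v'$ be adjacent lifts of $i,j$. Deleting the edge $vv'$ changes $T$ by at most $d^{-1/2}$. The resolvent $\mathcal R'$ of the modified operator therefore exists, and $\|\mathcal R'-\mathcal R\|\le8\gamma^{-2}d^{-1/2}\le\gamma/8$.

The cover is a forest, so $\mathcal R'_{v'v}=0$. The resolvent identity then gives $\mathcal R_{v'v}=d^{-1/2}b_{ij}\mathcal R'_{v'v'}\mathcal R_{vv}$. Substituting in $((z+y-T)\mathcal R)_{vv}=1$, we find that $G_i(z+y)\ne0$ and
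$$\Big|\frac1{G_i(z+y)}+\frac1d\sum_jb_{ij}^2G_j(z+y)-z-y\Big|\le\frac\gamma8.\qquad\square$$

*Proof of Theorem 1.1.* Put $\gamma=10d^{-1/2C_0}$. If $\gamma>1$, then $d$ is bounded and the theorem holds trivially for large $C$.

Otherwise, choose a maximal $\gamma/8$-separated subset of $\{z\in[-3,3]:\operatorname{dist}(z,\operatorname{sp}T)\ge\gamma\}$ that contains $\pm3$. It has $q\le49/\gamma$ points. Apply Proposition 2.1 to the $q$ models of Lemma 2.2. For every $z\in[-3,3]$ at distance at least $\gamma$ from $\operatorname{sp}T$, the matrix $z-X$ is then invertible and has the inertia of $\operatorname{diag}(G_i(z))$. Taking $z=\pm3$ shows that $\|X\|<3$, which settles the remaining $z$. $\square$

The rest of this section proves Proposition 2.1. Set
$$m=2kq,\qquad\kappa=2/\gamma,\qquad\delta=10^{-4}\gamma^2/m,\qquad\xi=d^{-1/24}.$$
We write $a\lesssim b$, or $a=O(b)$, if $|a|\le\delta^{-C}b$ for a universal $C$. Thus $k,m,\kappa\lesssim1$. By choosing $C_0$ large, we may assume that $\xi$ is smaller than any fixed power of $\delta$ that arises.

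### 2.1. A two-sided potential

We will use the following observation repeatedly.

**Lemma 2.3.** *Let $W\preceq W''\preceq W'$, where $W$ and $W'$ are invertible and have the same inertia. Then $W''$ is invertible with that inertia, and $W^{-1}\succeq W''^{-1}\succeq W'^{-1}$. If $W\prec W'$, then $W^{-1}\succ W'^{-1}$.*

*Proof.* Each eigenvalue of $W''$ lies between the corresponding eigenvalues of $W$ and $W'$, which have the same sign. For the inequalities, differentiate the inverse along line segments. $\square$

Form the direct sum of the $q$ models and their negatives $(-A,-a_e)$. This is one model with blocks of size $m$, and from now on $A,Z_e,X,\eta_e$ refer to it. Let $\mathcal A$ be the real space of Hermitian matrices $G=(G_{\alpha,\pm})_{\alpha\le q}$ that are block diagonal with respect to this direct sum.

Let $\mathcal O$ be the set of invertible $G\in\mathcal A$ such that, for every $\alpha$,

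- $G_{\alpha,+}$ and $-G_{\alpha,-}$ have the inertia of $\Gamma_\alpha(0)$;
- $G_{\alpha,+}+G_{\alpha,-}\succeq0$.

For $G\in\mathcal O$ we have $\operatorname{Tr}G\ge0$ and
$$g_i:=\operatorname{Tr}G_{ii}+2m\kappa\ge2m\kappa .$$

A *state* consists of disjoint sets $L,J\subseteq E$ of *live* and *deferred* edges, a point $x\in[-1,1]^E$, and a matrix $G\in\mathcal O$. We require that $x_e=\pm1$ for $e\notin L\cup J$, and that every vertex meeting $J$ meets at most $\delta d$ edges of $L\cup J$.

Let $U$ be the set of vertices that meet $L$. Let $S_{ij}$ be the number of live edges between $i$ and $j$, divided by $d$, and put $s_i=\sum_jS_{ij}$. Then $S_{ij}\le k/d$ and $s_i\le1$. Call $i\in U$ *light* if $s_i\le\delta$, and *heavy* otherwise. Define
$$u_i=\frac1d\sum_{e=\{i,j\}\in L}(2-x_e^2)g_j,$$
$$r_i=\delta u_i+\min(16u_i/\delta,\delta)+\delta(S^2g)_i+\kappa\min(s_i,\delta)+\delta\mathbf 1_{i\in U},$$
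$$\Sigma=\sum_{e\in L}(1-x_e^2)\eta_e(G)+\sum_ir_iP_i,\qquad\Lambda=G^{-1}+\Sigma+X(x).$$
Note that $\Sigma$ is nondecreasing in $G$, and that each term of $r_i$ is nondecreasing in $L$. The potential is
$$\Phi=\lambda_{\max}(\Lambda)+\theta\operatorname{Tr}G,\qquad\theta=\frac{\gamma}{16m\kappa|V|}.$$
A state is *admissible* if $\Phi\le-\gamma/4$.

Admissible states exist. Take $L=E$, $J=\varnothing$, $x=0$ and $G_{\alpha,\pm}=\pm\Gamma_\alpha(\mp\gamma/2)$. Then $G^{-1}+\eta(G)+A\preceq-3\gamma/8$. Also $g_i\le3m\kappa$, which gives $r_i\le\gamma/16$, and $\theta\operatorname{Tr}G\le\gamma/16$.

**Lemma 2.4.** *In an admissible state, $G\succeq-\kappa$ and $G$ is interior to $\mathcal O$. If $L$, $J$ and $(x_e)_{e\notin L}$ are kept fixed, then $\Phi$ attains its minimum over the remaining variables, and $\Lambda$ is a multiple of the identity at a minimizer.*

*Proof.* Put $W=G^{-1}$ and $\lambda=\lambda_{\max}(\Lambda)\le-\gamma/4$, and suppress $\alpha$. Since $\Sigma_++\Sigma_-\succeq0$, we have $W_++W_-\preceq2\lambda\le-\gamma/2$. Lemma 2.3 gives $G_++G_-\succ0$, so $G$ is interior to $\mathcal O$. It also shows that $W_\pm+t$ is invertible for $0\le t\le\gamma/2$. Hence $G\succeq-\kappa$.

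It follows that $W\preceq\lambda+\kappa+\|X(x)\|$. As $G$ is not negative definite, $\lambda$ is bounded below uniformly over admissible states. Therefore $\operatorname{Tr}G$, and with it $\|G\|$, is bounded above.

Now let $W'=\lambda-\Sigma-X(x)\succeq W$. Then
$$W_+\preceq W'_+\preceq-W'_-\preceq-W_-.$$
By Lemma 2.3, $G'=W'^{-1}$ belongs to $\mathcal O$ and $G'\preceq G$. Since $\Sigma$ is monotone, replacing $G$ by $G'$ preserves the inequality $\Lambda\preceq\lambda$. It strictly decreases $\Phi$ unless $G'=G$, that is, unless $\Lambda=\lambda$. Finally, $W'$ is uniformly bounded. We may thus minimize over a set on which both $G$ and $G^{-1}$ are bounded, and this set is compact. $\square$

**Lemma 2.5.** *In an admissible state with $|L|$ as small as possible, the following hold.*

1. *$|x_e|<1$ for every live edge.*
2. *Every live edge has a heavy endpoint.*
3. *Every light vertex $j$ satisfies $g_j<8ds_j/\delta^2$.*

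*Proof.* In each case we remove edges from $L$, keeping $G$ fixed, without increasing $\Lambda$. If $|x_e|=1$, simply remove $e$. For the other two cases, observe that $\eta_e(G)\succeq-(\kappa/d)(P_i+P_j)$.

If both endpoints of $e$ are light, move $e$ to $J$. The degree condition on $J$ is preserved. The term $\kappa\min(s_i,\delta)$ drops by $\kappa/d$ at each endpoint, which pays for the removal of $(1-x_e^2)\eta_e(G)$.

If $j$ is light and $g_j\ge8ds_j/\delta^2$, remove all live edges $e=\{i,j\}$ at $j$ and set $x_e=1$ on them. For each such edge,
$$(1-x_e)Z_e\preceq\frac{\delta g_j}{2d}P_i+\frac8{\delta g_j}P_j.$$
At $i$, the total cost of this edge is at most $\delta g_j/2d+\kappa/d$. This is at most $\delta g_j/d$, because $g_j\ge8/\delta^2$, and it is paid by the decrease of $\delta u_i$. At $j$, the total cost of all the edges is at most $8ds_j/(\delta g_j)+\kappa s_j\le\delta+\kappa s_j$. This is paid by $r_j$, which drops to zero. $\square$

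The main step is the following.

**Proposition 2.6.** *There is an admissible state with $L=\varnothing$.*

The deferred edges have small degree, and can be rounded by a known result. We use the extension of [MSS2] to arbitrary rank, due to Cohen [C] and Brändén [Br]. *If $Y_t$ are independent, finitely supported, positive semidefinite random matrices with $\sum_t\mathbf EY_t=\beta I$ and $\operatorname{Tr}Y_t\le R$, then $\|\sum_tY_t\|\le(\sqrt\beta+\sqrt R)^2$ with positive probability.*

*Proof of Proposition 2.1.* Take the state of Proposition 2.6, in which $G^{-1}+X(x)\preceq-\gamma/4$. For $e=\{i,j\}\in J$, let $\varepsilon_e$ be independent signs with means $x_e$, and put
$$Y_e=2d^{-1/2}(P_i+P_j)+(\varepsilon_e-x_e)Z_e\succeq0.$$
Then $\operatorname{Tr}Y_e=R:=4m/\sqrt d$ and $\sum_e\mathbf EY_e\preceq\beta:=2\delta\sqrt d$. Add deterministic positive matrices of trace at most $R$ to make the expected sum equal to $\beta I$. The result just quoted gives signs with
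$$\sum_{e\in J}(\varepsilon_e-x_e)Z_e\preceq2\sqrt{\beta R}+R\le\gamma/8.$$
Set $\varepsilon_e=x_e$ for $e\notin J$. Then $G^{-1}+X(\varepsilon)\preceq-\gamma/8$. For the $\alpha$th original model this says that
$$G_{\alpha,+}^{-1}\preceq y-X_\alpha(\varepsilon)\preceq-G_{\alpha,-}^{-1}\qquad(|y|\le\gamma/8),$$
and Lemma 2.3 concludes the proof. $\square$

### 2.2. Stability at a minimizer

We now prove Proposition 2.6. Choose an admissible state with $|L|$ minimal, and then minimize $\Phi$ as in Lemma 2.4, so that $\Lambda=\lambda I$. Suppose, for a contradiction, that $L\ne\varnothing$.

In the definition of $r_i$, replace $\min(16u_i/\delta,\delta)$ by a branch that attains the minimum at our state. This can only increase $\Phi$ and does not change it at our state, which therefore remains a local minimizer. The coefficient of $u_i$ in $r_i$ is now a constant $\beta_i$. We have $\beta_i=\delta+16/\delta$ if $u_i\le\delta^2/16$, and $\beta_i=\delta$ otherwise.

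After this change $\Sigma$ is affine in $G$. It depends on $x$ only through the term $-\sum_{e\in L}x_e^2K_e(G)$, where
$$K_e(G)=\eta_e(G)+\frac1d(\beta_ig_jP_i+\beta_jg_iP_j),\qquad e=\{i,j\}.$$
Let $K'_e$ be the linear part of $K_e$. The linear part of $\Sigma$ is the positive map
$$\mathcal T(Y)=\sum_{e\in L}(1-x_e^2)\eta_e(Y)+\sum_{i,j\in U}R_{ij}\operatorname{Tr}(Y_{jj})P_i,$$
where $\delta(S+S^2)\le R\lesssim S+S^2$ entrywise.

**Lemma 2.7.** *There is $\rho\in\mathcal A$ with $\rho\succ0$, $\operatorname{Tr}\rho=1$ and*
$$\rho=G(\mathcal T^*\rho+\theta)G.\tag{2.1}$$
*The map $Y\mapsto Y-\mathcal T(GYG)$ is invertible on $\mathcal A$.*

*Proof.* Since $\Lambda=\lambda I$, local minimality in $G$ gives
$$\lambda_{\max}\big(\mathcal T(Y)-G^{-1}YG^{-1}\big)+\theta\operatorname{Tr}Y\ge0\qquad\text{for all }Y\in\mathcal A.$$
The left side is the support function of the compact convex set of matrices $\mathcal T^*\rho-G^{-1}\rho G^{-1}+\theta$, where $\rho\succeq0$ and $\operatorname{Tr}\rho=1$. This set therefore contains zero. That is (2.1), and it implies $\rho\succ0$.

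The positive map $Y\mapsto G\mathcal T^*(Y)G$ sends $\rho$ to $\rho-\theta G^2\prec\rho$, so its spectral radius is less than one. The same holds for its adjoint. $\square$

Put $\rho_i=\operatorname{Tr}\rho_{ii}$ and $\mu_j=\sum_i\rho_iR_{ij}$, which is positive for $j\in U$. By (2.1),
$$\rho\succeq\sum_{j\in U}\mu_jGP_jG,\qquad\rho_i\ge\sum_{j\in U}\|G_{ij}\|_2^2\,\mu_j.\tag{2.2}$$
Let $\hat G=G+2\kappa$. Then $|G|\preceq\hat G$ and $g_i=\operatorname{Tr}\hat G_{ii}$. In particular,
$$\|G_{ij}\|_2\le\sqrt{g_ig_j}.\tag{2.3}$$

The next lemma selects the edges along which we will move.

**Lemma 2.8.** *There is a set $B\subseteq U$ with $|B|\lesssim\xi^4|U|$ such that $R_{ij}g_ig_j\lesssim\xi^9$ for all $i,j\in U\setminus B$. There is also a set $F\subseteq L$ with $|F|\gtrsim\xi^2|U|$ such that $g_ig_j\lesssim\xi d$ for all $\{i,j\}\in F$, and one of the following holds.*

(a) *$F$ is a matching, and $\|G_{ij}\|_2\le\frac\delta4\sqrt{g_ig_j}$ for every $\{i,j\}\in F$.*

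(b) *Every edge of $F$ has an endpoint $j$ that meets no other edge of $F$ and has $\beta_j\ge16/\delta$.*

*Proof.* All vectors and matrices in this proof are indexed by $U$, and vectors also denote diagonal matrices. We use twice that a nonnegative matrix $M$ with $Mv\le v$ for some positive vector $v$ has spectral radius at most one.

Let $f_i=\|G_{ii}\|_2$. By (2.2), $\rho_i\ge\delta f_i^2\sum_j(S^2)_{ij}\rho_j$. Hence $\|Sf\|^2=\|fS^2f\|\le1/\delta$. Since $g_i\le\sqrt mf_i+2m\kappa$, the operator $Sg$ also has norm $O(1)$. Testing it on indicator vectors, we obtain
$$\sum_{i\in I\text{ or }j\in I}S_{ij}g_j\lesssim\sqrt{|U||I|}\qquad(I\subseteq U).\tag{2.4}$$

Let $B=\{j:s_jg_j>\xi^{-2}\}$. Taking $I=B$ in (2.4) gives $|B|\lesssim\xi^4|U|$. A heavy vertex $j\notin B$ has $g_j\lesssim\xi^{-2}$. By Lemma 2.5(3), a light vertex $j\notin B$ has $g_j^2\lesssim ds_jg_j\le\xi^{-26}$. Thus $g_j\lesssim\xi^{-13}$ off $B$.

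By Lemma 2.5(2), every live edge $\{i,j\}$ that avoids $B$ therefore satisfies $g_ig_j/d\lesssim\xi^9$. For any $i,j\notin B$ we also have
$$(S^2)_{ij}g_ig_j\le\frac kd\,s_ig_i\,g_j\lesssim\xi^9.$$
This proves the assertion about $B$.

Suppose first that at least half of the vertices $j\in U$ have $u_j\le\xi$. These vertices are light and have $\beta_j\ge16/\delta$. By Lemma 2.5(2), no two of them are joined by a live edge. For each such $j$, put into $F$ a live edge to a neighbor $i$ for which $g_i$ is smallest. Then $g_i\le u_j/s_j$, so Lemma 2.5(3) gives $g_ig_j\le8\xi d/\delta^2$. This is case (b).

In the remaining case, $\sum_{i,j}S_{ij}g_j\ge\frac12\sum_ju_j\ge\xi|U|/4$. Call a pair $\{i,j\}$ *bad* if $\|G_{ij}\|_2>\frac\delta4\sqrt{g_ig_j}$, and let $S'$ be the restriction of $S$ to bad pairs. Entrywise,
$$\|G_{ij}\|_2^2\ge\frac{\delta^2d}{16k}\,g_iS'_{ij}g_j,\qquad\mu_j\ge\delta\sum_lS'_{jl}\rho_l.$$
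By (2.2), the spectral radius of $(gS')^2$ is $O(1/d)$. Hence $\|g^{1/2}S'g^{1/2}\|\lesssim\xi^{12}$, and
$$\sum_{i,j\notin B}S'_{ij}g_j\lesssim\xi^{-13/2}\sum_{i,j}S'_{ij}\sqrt{g_ig_j}\lesssim\xi^5|U|.$$
Let $F$ be a maximal matching among the live edges that avoid $B$ and are not bad. Let $I$ consist of $B$ and the endpoints of $F$. Every live edge that avoids $I$ is bad, so (2.4) gives
$$\xi|U|\lesssim\sqrt{|U||I|}+\xi^5|U|.$$
Thus $|I|\gtrsim\xi^2|U|$. As $|B|\lesssim\xi^4|U|$, we conclude that $|F|\gtrsim\xi^2|U|$. This is case (a). $\square$

### 2.3. The second variation

Fix $h\in\mathbb R^F$. By Lemma 2.7 and the implicit function theorem, there is a smooth curve $G(t)$ with $G(0)=G$ and $\Lambda(x+th,G(t))=\lambda I$. Write $\dot G(0)=GYG$. Differentiating gives
$$Y=H+N+D,\tag{2.5}$$
where
$$H=\sum_eh_eZ_e,\qquad N=-2\sum_ex_eh_eK_e(G),\qquad D=\mathcal T(GYG).$$
All four matrices depend linearly on $h$.

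Along this curve, $\Phi$ equals $\operatorname{Tr}\rho\Lambda+\theta\operatorname{Tr}G$. By (2.1), the latter function is stationary in $G$ at $t=0$. The coefficient of $t^2$ in $\Phi$ is therefore
$$\mathcal H(h)=\operatorname{Tr}\rho YGY-\sum_eh_e^2\operatorname{Tr}\rho K_e(G)-2\sum_ex_eh_e\operatorname{Tr}\rho K'_e(GYG).\tag{2.6}$$
Local minimality implies $\mathcal H(h)\ge0$. We will construct a random $h$ with $\mathbf E\mathcal H(h)<0$.

Define
$$Q(Y)=\operatorname{Tr}\rho Y\hat GY,\qquad w_e=\frac{\beta_i\rho_ig_j+\beta_j\rho_jg_i}{d}\quad(e=\{i,j\}).$$
The form $Q$ is positive definite, and $|\operatorname{Tr}\rho YGY'|^2\le Q(Y)Q(Y')$. We have
$$\operatorname{Tr}\rho K_e(G)=\operatorname{Tr}\rho\eta_e(G)+w_e,\qquad|\operatorname{Tr}\rho\eta_e(G)|\lesssim w_e.$$
If $M$ is supported on the diagonal block of $i$, then $Q(M)\le\rho_ig_i\|M\|_2^2$. Expanding in blocks and using (2.3), we find for $e\in F$ that
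$$Q(Z_e)\lesssim w_e,\qquad Q(K_e(G))\lesssim w_e\frac{g_ig_j}d\lesssim\xi w_e.\tag{2.7}$$

We also need two seminorms that involve only diagonal blocks:
$$|M|^2=\sum_{i\in U}\rho_ig_i\|M_{ii}\|_2^2,\qquad[M]^2=\sum_{j\in U}\frac{\mu_j}{g_j}\|M_{jj}\|_2^2.$$
Since $G\hat G^{-1}G\preceq\hat G$, we have $\|P_jGYGP_j\|_2^2\le g_j\|P_jGY\hat G^{1/2}\|_2^2$. Summing and using (2.2) yields
$$[GYG]^2\le Q(Y)\qquad\text{for every }Y\in\mathcal A.\tag{2.8}$$

**Lemma 2.9.** *There is a subspace of $\mathbb R^F$ of codimension $O(\xi|F|)$ on which $Q(D)\le\xi Q(Y)$.*

*Proof.* Let $\mathcal V\subseteq\mathcal A$ consist of the matrices supported on the diagonal blocks of $U\setminus B$. Let $\mathcal T_0$ be the compression of $\mathcal T$ to $\mathcal V$, and let $M\in\mathcal V$ be the corresponding part of $GYG$. We impose three sets of linear conditions on $h$.

First, require that $D_{jj}=0$ and $(GYG)_{jj}=0$ for all $j\in B$. These are at most $2m^2|B|$ conditions. They ensure that $D=\mathcal T_0M$.

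Second, the trace of $Q$ on the Hilbert space $(\mathcal V,|\cdot|)$ is at most $m^2|U|$. Require $D$ to be orthogonal to the eigenvectors with eigenvalue above $\xi^{-3}$. This costs $O(\xi^3|U|)$ conditions, and gives $Q(D)\le\xi^{-3}|D|^2$.

Third, consider $\mathcal T_0$ as a map from $(\mathcal V,[\,\cdot\,])$ to $(\mathcal V,|\cdot|)$. Its component from block $j$ to block $i$ has norm $O(R_{ij})$ with respect to $\|\cdot\|_2$. By Lemma 2.8 and the definition of $\mu_j$, its squared Hilbert–Schmidt norm is at most $O(1)$ times
$$\sum_{i,j\in U\setminus B}\frac{\rho_ig_ig_j}{\mu_j}R_{ij}^2\le|U|\max_{i,j\in U\setminus B}R_{ij}g_ig_j\lesssim\xi^9|U|.$$
Require $M$ to be orthogonal to the right singular vectors with singular value above $\xi^2$. This costs $O(\xi^5|U|)$ conditions, and gives $|D|^2\le\xi^4[M]^2$.

By (2.8), these conditions imply $Q(D)\le\xi Q(Y)$. Their total number is $O(\xi^3|U|)=O(\xi|F|)$. $\square$

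*Proof of Proposition 2.6.* Use the coordinates $\zeta_e=\sqrt{w_e}\,h_e$. Let $\Pi$ be the orthogonal projection, in these coordinates, onto the subspace of Lemma 2.9, and take $\zeta\sim N(0,\Pi)$. Two facts about this distribution will be used.

- The expectation of a positive semidefinite quadratic form in $\zeta$ is at most its trace.
- If $c_e\lesssim w_e$, then $\mathbf E\sum_ec_eh_e^2=\sum_ec_e/w_e+O(\xi|F|)$.

By (2.7), $\mathbf EQ(H)\lesssim|F|$ and $\mathbf EQ(N)\lesssim\xi|F|$. Lemma 2.9 and (2.5) give $Q(D)\lesssim\xi(Q(H)+Q(N))$. Therefore
$$\mathbf EQ(Y-H)\lesssim\xi|F|,\qquad\mathbf E\operatorname{Tr}\rho YGY=\mathbf E\operatorname{Tr}\rho HGH+O(\sqrt\xi|F|).\tag{2.9}$$

*The first two terms of (2.6).* Write
$$\operatorname{Tr}\rho HGH=\operatorname{Tr}\rho H(G+\kappa)H-\kappa\operatorname{Tr}\rho H^2.$$
The first form on the right is positive semidefinite. For the second, we claim that
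$$\operatorname{Tr}\rho H^2\ge\sum_eh_e^2\nu_e,\qquad\text{where }\nu_e\ge0\text{ and }0\le\kappa(\operatorname{Tr}\rho Z_e^2-\nu_e)\le w_e/4.$$
In case (a), $H^2=\sum_eh_e^2Z_e^2$, and we take $\nu_e=\operatorname{Tr}\rho Z_e^2$. In case (b), let $j$ be the distinguished endpoint of $e$. Then $P_jH=h_eP_jZ_e$, so we may take $\nu_e=\operatorname{Tr}\rho Z_eP_jZ_e$. The loss is at most $\kappa\rho_j/d\le w_e/4$. In both cases $\kappa\nu_e\lesssim w_e$.

Next, $Z_eGZ_e-\eta_e(G)$ consists of the two off-diagonal blocks of $Z_eGZ_e$. The trace norm of $\rho_{ij}$ is at most $\sqrt{\rho_i\rho_j}$. Hence
$$|\operatorname{Tr}\rho Z_eGZ_e-\operatorname{Tr}\rho\eta_e(G)|\le\frac2d\sqrt{\rho_i\rho_j}\,\|G_{ij}\|\le\frac{w_e}4.$$
In case (a), the last inequality follows from the bound on $G_{ij}$ and $\beta_i,\beta_j\ge\delta$. In case (b), it follows from (2.3) and
$$2\sqrt{\rho_ig_j\rho_jg_i}\le\frac\delta4\rho_ig_j+\frac4\delta\rho_jg_i.$$
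Combining these estimates with the two facts above, we obtain
$$\mathbf E\Big[\operatorname{Tr}\rho HGH-\sum_eh_e^2\operatorname{Tr}\rho K_e(G)\Big]\le-\frac{|F|}2+O(\xi|F|).\tag{2.10}$$

*The last term of (2.6).* This term equals $\langle\zeta,\mathcal B(Y)\rangle$, where
$$\mathcal B(Y)_e=-2x_ew_e^{-1/2}\operatorname{Tr}\rho K'_e(GYG).$$
For any $Y\in\mathcal A$, writing $M=GYG$, we have
$$|\mathcal B(Y)_e|\lesssim\frac{\rho_i\|M_{jj}\|_2+\rho_j\|M_{ii}\|_2}{d\sqrt{w_e}}.\tag{2.11}$$
Now $w_e\ge\delta\rho_ig_j/d$ and $\sum_iS_{ij}\rho_i\le\mu_j/\delta$. Squaring (2.11), summing over $F$ and using (2.8) gives
$$\|\mathcal B(Y)\|^2\lesssim[M]^2\le Q(Y).$$
By (2.9) and the Cauchy–Schwarz inequality, $\mathbf E|\langle\zeta,\mathcal B(Y-H)\rangle|\lesssim\sqrt\xi|F|$.

It remains to treat $\mathcal B(H)=\mathcal C\zeta$, where the matrix $\mathcal C$ has columns $\mathcal B(Z_e)/\sqrt{w_e}$. By (2.7), $\|\mathcal C\|_2^2\lesssim|F|$. By (2.3),
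$$\|(GZ_eG)_{jj}\|_2\le2g_j\sqrt{g_ig_j/d},$$
and likewise with $i$ and $j$ exchanged. Thus (2.11) gives $|\mathcal C_{ee}|\lesssim\sqrt\xi$. Consequently,
$$|\mathbf E\langle\zeta,\mathcal C\zeta\rangle|\le|\operatorname{Tr}\mathcal C|+\|\mathcal C\|_2\|I-\Pi\|_2\lesssim\sqrt\xi|F|.$$

Together with (2.9) and (2.10), this shows that
$$\mathbf E\mathcal H(h)\le-\tfrac12|F|+O(\sqrt\xi|F|)<0.$$
This contradicts local minimality. Hence $L=\varnothing$. $\square$

## 3. Extensions and complements

### 3.1. Matrix coefficients and deterministic perturbations

Proposition 2.1 places no restriction on the structure of $A$. Given a model as in Section 2, let $\mathsf c_e$ be free standard circular variables in a $C^*$-probability space with faithful trace $\tau$, and define
$$X_{\rm free}=A\otimes1+d^{-1/2}\sum_{e=(i,j)}\big(E_{ij}\otimes a_e\otimes\mathsf c_e+E_{ji}\otimes a_e^*\otimes\mathsf c_e^*\big).$$
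This is a matrix-valued semicircular operator with mean $A$ and covariance $\eta$. Its norm is at most $\|A\|+2$. For real $z\notin\operatorname{sp}(X_{\rm free})$, the matrix $G(z)=(\mathrm{id}\otimes\tau)(z-X_{\rm free})^{-1}$ is invertible and satisfies
$$G(z)^{-1}+\eta(G(z))+A=z.\tag{3.1}$$
This is the standard matrix Dyson equation [L, HT]. It holds for large $|z|$, and extends to the resolvent set by analyticity.

**Theorem 3.1.** *There is a universal constant $C$ with the following property. If $0<\gamma\le1$ and $d\ge(2k(1+\|A\|)/\gamma)^C$, then some $\varepsilon\in\{-1,1\}^E$ satisfies*
$$\operatorname{sp}(X(\varepsilon))\subseteq\operatorname{sp}(X_{\rm free})+[-\gamma,\gamma].$$
*For every real $z$ outside this set, $z-X(\varepsilon)$ has the inertia of $G(z)$.*

*Proof.* If $\operatorname{dist}(z,\operatorname{sp}X_{\rm free})\ge\gamma$, then (3.1) shows that $\Gamma(y)=G(z+y)$ is a $\gamma$-certificate for the model with $A$ replaced by $A-z$. Proceed as in the proof of Theorem 1.1, with $[-\|A\|-3,\|A\|+3]$ in place of $[-3,3]$. $\square$

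### 3.2. Polynomials

We prove Theorem 1.2 together with its directed analogue. A digraph is *$d$-regular* if it has no loops or repeated arcs and all its in-degrees and out-degrees equal $d$.

**Theorem 3.2.** *Theorem 1.2 holds. It remains true for $*$-polynomials if some of the graphs are $d_N$-regular digraphs, provided the corresponding limits are standard circular variables.*

*Proof.* For a digraph, replace $X$ by the Hermitian pair $(X+X^*)/\sqrt2$ and $(X-X^*)/\mathrm i\sqrt2$. We are then considering Hermitian matrices $X_t^N$ and free semicircular variables $\mathsf s_t$. By adding a graph, we may assume there are at least two of them.

Consider a pencil $\mathsf L(X)=I\otimes a_0+\sum_tX_t\otimes a_t$ with Hermitian matrix coefficients. Let $(V,E)$ be the union of the graphs, with their edges kept distinct. Its degrees are at most $2\ell d_N$, and its multiplicities are at most $2\ell$. After multiplication by a constant, $\mathsf L(X)$ is a model on $(V,E)$. Regularity gives
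$$\eta(I\otimes Y)=I\otimes\sum_ta_tYa_t.$$
Let $G_0(z)=(\mathrm{id}\otimes\tau)(z-\mathsf L(\mathsf s))^{-1}$. By the Dyson equation for $\mathsf L(\mathsf s)$, the matrices $I\otimes G_0(z+y)$ provide certificates at all $z\notin\operatorname{sp}\mathsf L(\mathsf s)$.

Finitely many pencils can be given a common block size $k\ge2\ell$ by tensoring with identity matrices. Proposition 2.1 then handles them simultaneously, at any fixed accuracy, once $N$ is large. A diagonal argument over pencils with rational coefficients produces signings for which
$$\operatorname{sp}\mathsf L(X^N)\subseteq\operatorname{sp}\mathsf L(\mathsf s)+o(1)[-1,1].$$
In particular the norms $\|X_t^N\|$ are bounded, so this inclusion extends to every pencil by approximation.

The linearization theorem of [HT] states that these inclusions imply $\limsup_N\|p(X^N)\|\le\|p(\mathsf s)\|$ for every polynomial $p$. Along any free ultrafilter, $\mathsf s_t\mapsto(X_t^N)_N$ therefore defines a unital $*$-homomorphism from $C^*(\mathsf s)$ to the ultraproduct of the matrix algebras. The algebra generated by two or more free semicircular variables is simple and has a unique tracial state [D]. The homomorphism is thus isometric and trace preserving, which gives both limits. $\square$

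### 3.3. The role of the pattern

The restriction on parallel edges cannot be dropped, even though each summand $Z_e$ has bounded rank and norm at most $d^{-1/2}$.

To see this, join two vertices by $d$ parallel edges $(1,2)$, where $4$ divides $d$. Give each vertex the space $\mathbb C^4\oplus\bigwedge^2\mathbb C^4$. For each standard basis vector $e_t$ of $\mathbb C^4$, give $d/4$ of the edges the coefficient $v\mapsto e_t\wedge v$, defined to be zero on $\bigwedge^2\mathbb C^4$. Let $A$ be the projection onto the copy of $\mathbb C^4$ at vertex $2$.

For every signing, the off-diagonal block is $v\mapsto y\wedge v$ for some $y$. This map has a kernel in $\mathbb C^4$, so $1\in\operatorname{sp}(X(\varepsilon))$.

In the free model, the same block has column variance $3/4$ and row variance $1/2$. Writing each circular variable as a creation operator plus an annihilation operator shows that the block is bounded below by $(\sqrt3-\sqrt2)/2$. The free spectrum therefore avoids a neighborhood of $1$ that does not depend on $d$. Unlike a bound on the norm, Theorem 3.1 requires the signing to behave noncommutatively.

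## 4. Examples

### 4.1. Lifts of graphs

Each signing of a graph determines a 2-lift. The spectrum of the lift consists of the eigenvalues of the graph together with those of the signing, which are called *new* [BL]. Lifting changes neither the maximal degree nor the spectrum of the universal cover. Iterating Theorem 1.1 gives the following.

**Corollary 4.1.** *Every finite simple graph of maximal degree at most $d$ has an infinite tower of 2-lifts in which all new eigenvalues lie within $Cd^{1/2-c}$ of the spectrum of the universal cover.*

For a regular graph the cover has no gaps, and the statement reduces to the norm bound $2\sqrt{d-1}+Cd^{1/2-c}$. The counterexamples of [X, Be1] show that some error term is necessary there. For an irregular graph, the corollary also excludes new eigenvalues from every macroscopic gap, at each step of the tower.

### 4.2. Rectangular matrices

The singular values of a dense rectangular sign matrix typically lie between the difference and the sum of the square roots of its dimensions. Both edges can be attained with any biregular pattern.

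**Corollary 4.2.** *Suppose that an $n_1\times n_2$ matrix of zeros and ones has $d_1$ ones in each row and $d_2$ ones in each column, where $d_1\ge d_2\ge2$. Its entries can be signed so that all $n_1$ singular values lie in*
$$\Big[\sqrt{d_1}-\sqrt{d_2}-Cd_1^{1/2-c},\ \sqrt{d_1}+\sqrt{d_2}+Cd_1^{1/2-c}\Big].$$

*Proof.* Apply Theorem 1.1 to the associated bipartite graph, and let $\Delta$ be its error term. The cover is the biregular tree. Its nonzero spectrum is contained in
$$\pm\big[\sqrt{d_1-1}-\sqrt{d_2-1},\ \sqrt{d_1-1}+\sqrt{d_2-1}\big],$$
and the spectral measure at a vertex of degree $d_1$ is symmetric and has no atom at zero [GM]. The upper bound follows at once.

The lower bound is vacuous, after doubling $C$, unless $\sqrt{d_1}-\sqrt{d_2}>2\Delta$. In that case, take any $z$ with $\Delta<z<\sqrt{d_1}-\sqrt{d_2}-\Delta$. For each of the $n_1$ rows,
$$G_i(z)=\int\frac{z}{z^2-t^2}\,d\nu(t)<0,$$
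where $\nu$ is the spectral measure above. By the second part of Theorem 1.1, the signed bipartite matrix has at least $n_1$ eigenvalues above $z$. These are the singular values. $\square$

### 4.3. Directed graphs

For a nonnormal matrix, the norm can substantially overestimate the spectral radius. Control of polynomials gives the radius predicted by the circular law.

**Corollary 4.3.** *Every $d$-regular digraph has a signing of its arcs with spectral radius at most $(1+o(1))\sqrt d$. The error tends to zero as $d\to\infty$, uniformly over the digraph.*

*Proof.* Suppose that the bound $(1+\epsilon)\sqrt{d_N}$ fails for every signing along some sequence of digraphs with $d_N\to\infty$. Let $X^N$ be the normalized signings from Theorem 3.2. A standard circular variable $\mathsf c$ has spectral radius one [HL], so $\|\mathsf c^p\|^{1/p}<1+\epsilon$ for some $p$. The spectral radius of $X^N$ is at most $\|(X^N)^p\|^{1/p}$, which converges to $\|\mathsf c^p\|^{1/p}$. This is a contradiction. $\square$
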